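\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\EE}{\mathfrak{E}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dive}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
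\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Nodal Domains of Hyperbolic Random Waves]{Nodal Domains of Hyperbolic Random Waves:\\ Variance Asymptotics and Central Limit Theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random Waves, Hyperbolic Space, Nodal Domains, Wiener Chaos}

\begin{document}

\begin{abstract}
We prove that the number of nodal domains of the Gaussian random wave on hyperbolic space, counted in a large ball, has variance asymptotic to a positive multiple of the volume and satisfies a central limit theorem with a polynomial rate. This is the hyperbolic form of the fluctuation law predicted by Bogomolny and Schmit. It holds in every dimension and at every frequency above the bottom of the spectrum. Volume order variance and asymptotic normality also hold for excursion components at every level, for components of a prescribed topology, and for the nodal volume. The covariance of the field is not square integrable, and no percolation hypothesis is made. The proofs combine a multipole expansion on the sphere at infinity with a mass transport bound on large components.
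\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
This paper determines the fluctuations of the number of nodal domains of the Gaussian random wave on hyperbolic space, in the large domain limit. Grotto and Peccati \cite{GP} used Wiener chaos expansions to study integrals of functions of this field, and left the nodal volume as an open problem. We solve that problem for large balls. Our main concern, however, is with quantities that are not integrals of any local expression in the field. For these we prove a general limit theorem that requires no knowledge of the chaos coefficients.

\subsection{First definitions}
Let $\Hn$, $n\ge2$, have curvature $-1$, distance $d$ and volume $m$. Fix an origin $o$, and write $B_R$ for the open ball $B(o,R)$. Put
\[
\sigma=\tfrac{n-1}2,\qquad \lambda=\sigma^2+\alpha^2\quad(\alpha\ge0),\qquad V_R=m(B_R)\sim c_ne^{2\sigma R}.
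\]
The \emph{hyperbolic random wave} $u=u_\lambda$ is the smooth centered Gaussian field of unit variance that has an isometry invariant law and solves $\dive\nabla u+\lambda u=0$. Its covariance is $F_\lambda(d(x,y))$, where $F_\lambda$ is the spherical function \cite[Section 2]{GP}.

A \emph{nodal domain} is a connected component of $\{u\ne0\}$. Let $N(R)$ be the number of nodal domains whose closure lies in $B_R$. This is also the number of components of $\{u=0\}$ contained in $B_R$. Let $\LL(R)$ be the $(n-1)$-dimensional measure of $\{u=0\}\cap B_R$.

\subsection{Motivation and background}
On the basis of a percolation model, Bogomolny and Schmit \cite{BS} predicted that the number of nodal domains of a planar random wave is asymptotically Gaussian, with mean and variance proportional to the area. Nazarov and Sodin \cite{NS09,NS16} proved the law of large numbers, and Sarnak and Wigman \cite{SW} refined it according to topology.

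Much less is known about fluctuations. For random spherical harmonics, the variance of the nodal count grows at least like a small power of the degree \cite{NS20}. For Euclidean random waves, Beliaev, McAuley and Muirhead gave lower bounds at certain nonzero levels \cite{BMM1} and upper bounds \cite{BMM3}. The same authors proved a central limit theorem (CLT) for component counts of fields with rapidly decaying correlations \cite{BMM2}; see \cite{HL,McA} for other topological functionals. The decay assumptions in these CLTs exclude monochromatic waves, whose covariance is not even square integrable. We know of no published result that gives the order of the variance, or the limit law, of the nodal count of an isotropic monochromatic wave. For the nodal length of the planar wave, on the other hand, chaos expansions give both \cite{NPRo}.

The hyperbolic wave is the model proposed in \cite{ABL} for eigenfunctions on hyperbolic manifolds of large volume. It shares the main difficulties of the Euclidean one. Its covariance oscillates and is not square integrable, and its restriction to any open set determines it everywhere. It also has unbounded nodal domains (Remark \ref{r:unbounded}), and boundary effects in $B_R$ are of leading order. Limit theorems in hyperbolic balls have been obtained for Poisson models \cite{HLS,TY}, and they can fail to be Gaussian \cite{HHT}. Variance asymptotics are known for zeros of hyperbolic Gaussian analytic functions \cite{Bu}.

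\subsection{Main contributions}
Write $\widetilde X=(X-\E X)/\sqrt{\var X}$, and let $\mathbf W_1$ be the $1$-Wasserstein distance.

\begin{theorem}\label{t:main}
Let $n\ge2$ and $\lambda>\sigma^2$. There are constants $\nu,v,c,C\in(0,\infty)$, depending only on $n$ and $\lambda$, such that as $R\to\infty$
\[
\E N(R)\sim\nu V_R,\qquad \var N(R)\sim vV_R,\qquad
\mathbf W_1\big(\widetilde{N}(R),\mathcal N(0,1)\big)\le CV_R^{-c}.
\]
\end{theorem}

The condition on $\lambda$ is necessary. The first Dirichlet eigenvalue of a bounded domain exceeds $\sigma^2$, so $N(R)=0$ when $\lambda=\sigma^2$. Theorem \ref{t:main} is a special case of the first of two applications of our general result, Theorem \ref{t:general}:
\begin{itemize}
\item[(a)] Theorem \ref{t:count} gives volume order variance and a CLT for the number of excursion components at \emph{every} level, and of every topological type that occurs.
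\item[(b)] Theorem \ref{t:volume} gives exact variance asymptotics and a CLT for $\LL(R)$.
\end{itemize}

The proof has three parts. First, we attach each component to its \emph{apex}, the point of its convex hull closest to $o$. A component whose apex is at depth $t$ below $\partial B_R$ lies in a region of volume about $e^{2\sigma t}$ behind the apex. An expansion of plane waves shows that distant regions of this kind are almost independent, and the loss is only polynomial in $t$.

Second, the layer at depth $t$ has volume about $e^{-2\sigma t}V_R$. It is therefore enough that the number of apexes in a unit ball at depth $t$ has second moment $O(e^{(2\sigma-c)t})$. We prove this with $c=1/2$, by mass transport and connectedness. This bound takes the place of the arm estimates of percolation theory.

Third, the counts in many thin spherical shells have a total variance of Poissonian size. This forces the limiting variance to be positive.

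\begin{remark}
The frequency is fixed throughout. We make no claim about the limit $\lambda\to\infty$ or about the Euclidean conjecture, and we do not optimize the exponent $c$.
\end{remark}

\subsection{Structure}
Section \ref{s:geom} sets up the geometry and states the localization estimate for the field. Section \ref{s:clt} proves the general limit theorem and gives the two applications. The analytic and geometric estimates used there are proved in Section \ref{s:tech}.

\subsection{Notation}
We write $\|\cdot\|_q$ for the norm of $L^q(\PP)$, vectors being measured in the Euclidean norm. We abbreviate $dm(z)$ to $dz$. Positive constants $c,C$ may change from line to line. They may depend on $n$, $\lambda$ and the functional under study, but not on the parameters $R,T,M,k,z,\eps,\delta$ introduced below.

\section{Geometry of Hyperbolic Balls and Random Waves}\label{s:geom}

We use the Poincar\'e ball with $o=0$, and $|\cdot|$ denotes the Euclidean norm of its points. The sphere $S=S^{n-1}$ has dimension $2\sigma$, and $\varsigma$ is its uniform probability measure. For $z\ne o$ put $\theta(z)=z/|z|$. Note that $1-|z|\le2e^{-d(o,z)}$.

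\subsection{Depth, tents and apexes}
Fix $R\ge1$. For $z\in B_{R+1}$ and $K\ge1$, define the \emph{depth} and the \emph{tent} of $z$ by
\[
t(z)=R+1-d(o,z),\qquad \TT_K(z)=\{x\in B_{R+K}:\ |x-z|\le Ke^{-d(o,z)}\}.
\]
The ball $B(x,1)$ has Euclidean diameter at most $C(1-|x|)$. Hence the $1$-neighborhood of $\TT_K(z)$ lies in $\TT_{K'}(z)$, for some $K'=K'(K)$. Polar coordinates give $m(\TT_K(z))\le C_Ke^{2\sigma t(z)}$. Consequently $\TT_K(z)$ is covered by $C_Ke^{2\sigma t(z)}$ unit balls with centers in it.

The \emph{apex} $p(A)$ of a nonempty bounded set $A$ is the point of the hyperbolic convex hull $\conv\bar A$ closest to $o$.

\begin{lemma}\label{l:apex}
\emph{(i)} If $\bar A\subset B_R$ and $p(A)\in B(z,1)$, then $\bar A\subset B(z,t(z)+3)\cap\TT_{K_0}(z)$, where $K_0$ is an absolute constant.

\emph{(ii)} If $A,A'$ are at Hausdorff distance at most $\eta\le1$, then $d(p(A),p(A'))\le C\sqrt\eta$.
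\end{lemma}

\begin{proof}
Let $p=p(A)$ and $x\in\conv\bar A$. The angle at $p$ between $o$ and $x$, if defined, is at least $\pi/2$. By the law of cosines,
\begin{equation}\label{e:cos}
\cosh d(o,p)\,\cosh d(p,x)\le\cosh d(o,x).
\end{equation}
In case (i) this gives $\cosh d(p,x)\le2e^{t(z)}$, and so $d(z,x)<t(z)+3$. Inserting the formula $\cosh d(p,x)=1+\frac{2|x-p|^2}{(1-|x|^2)(1-|p|^2)}$ in \eqref{e:cos} gives $|x-p|\le1-|p|^2$. This proves the inclusion in the tent.

Neighborhoods of convex sets are convex, so in case (ii) the two hulls are at Hausdorff distance at most $\eta$. Choose $x\in\conv\bar A$ with $d(x,p(A'))\le\eta$. Then $d(o,x)\le d(o,p)+2\eta$, and \eqref{e:cos} gives $\cosh d(p,x)\le e^{2\eta}$.
\end{proof}

\subsection{Hyperbolic random waves}
Regard $\HH=L^2(S,\varsigma;\C)$ as a real Hilbert space, with inner product $\operatorname{Re}\int\phi\bar\psi\,d\varsigma$. Let $W$ be an isonormal Gaussian process on $\HH$. The plane waves
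\[
e_x(\vartheta)=\Big(\frac{1-|x|^2}{|x-\vartheta|^2}\Big)^{s},\qquad s=\sigma-i\alpha,
\]
satisfy $\int e_x\bar e_y\,d\varsigma=F_\lambda(d(x,y))$; see \cite[Section 2]{GP}. We may therefore take $u(x)=W(e_x)$. In particular $u(o)=W(1)$.

Every solution $h$ of the eigenvalue equation satisfies $\|h\|_{C^j(B(x,1))}\le C_j\int_{B(x,2)}|h|$, by elliptic regularity. So every centered Gaussian solution satisfies, for $1\le q<\infty$,
\begin{equation}\label{e:ell}
\big\|\,\|h\|_{C^j(B(x,1))}\big\|_q\le C_{j,q}\sup_{y\in B(x,2)}\|h(y)\|_2 .
\end{equation}
At each point, $u$ and $\nabla u$ are independent, and $\nabla u$ has covariance $(\lambda/n)I$.

\subsection{Localization at infinity}
By analyticity, the vectors $e_x$ with $x$ in a tent span the same closed space as all the $e_x$. The next statement shows that, to a given precision, a much smaller space suffices. It is proved in Section \ref{ss:multipole}.

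\begin{proposition}\label{p:loc}
For $\theta\in S$ and $\eps>0$ there are closed subspaces $\EE_M(\theta,\eps)\subset\HH$, increasing in $M\in\{1,2,\dots\}$ and equivariant under rotations, whose orthogonal projections $\Pi_M^{\theta,\eps}$ satisfy
\begin{align}
\|e_x-\Pi_M^{\theta,\eps}e_x\|&\le C2^{-M}\qquad\text{if }|x-\theta|\le\eps,\label{e:approx}\\
\|\Pi_M^{\theta,\eps}\Pi_{M'}^{\theta',\eps}\|&\le C(MM')^{2\sigma}\big(1+|\theta-\theta'|/\eps\big)^{-3\sigma/2},\label{e:angle}\\
\|\Pi_M^{\theta,\eps}1\|&\le CM^{2\sigma+2}\eps^\sigma\qquad\text{if }\alpha>0.\label{e:one}
\end{align}
\end{proposition}

\section{Nonlocal Functionals: Variance Asymptotics and CLTs}\label{s:clt}

\subsection{Tools from Gaussian analysis}
We refer to \cite{NP} for background. Let $J_q$ be the projection onto the $q$th Wiener chaos of $W$, and put
\[
\widehat Y=Y-J_0Y-J_1Y .
\]
Given a closed subspace $\EE\subset\HH$, call $Y$ \emph{$\EE$-measurable} if it is a function of $W|_\EE$. Its $q$th chaos kernel then belongs to $\EE^{\otimes q}$. Suppose that the random vectors $Y,Y'$ are measurable for subspaces with projections $\Pi,\Pi'$. Summing over $q\ge2$ gives a form of Gebelein's inequality:
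\begin{equation}\label{e:geb}
|\E\langle\widehat Y,\widehat Y'\rangle|\le\|\Pi\Pi'\|^2\,\|Y\|_2\,\|Y'\|_2 .
\end{equation}

Let $\DD$ be the Malliavin derivative and $P_\tau$ the Ornstein--Uhlenbeck semigroup, which commutes with conditioning on $W|_\EE$. For bounded $Y$ and $\tau\le1$, Mehler's formula gives the almost sure bounds
\begin{equation}\label{e:smooth}
\|\DD^qP_\tau Y\|_{\HH^{\otimes q}}\le C\tau^{-q/2}\|Y\|_\infty,\qquad q=1,2.
\end{equation}
Finally, we use the second order Poincar\'e inequality of Chatterjee \cite{Ch}, in the form of \cite[Theorem 1.1]{NPRe}: for nonconstant $G\in\mathbb D^{2,4}$,
\begin{equation}\label{e:poinc}
\mathbf W_1(\widetilde G,\mathcal N(0,1))\le\frac{\sqrt{10}}{2\var G}\,
\E\big[\|\DD^2G\|_{\rm op}^4\big]^{1/4}\,\E\big[\|\DD G\|^4\big]^{1/4}.
\end{equation}

\subsection{CLTs for integrated scores}

\begin{definition}
Fix $K\ge1$ and $\kappa\in(0,\frac12]$. A \emph{score} at radius $R\ge1$ is a measurable map $Z:B_{R+1}\times C^\infty(\Hn)\to\R^k$ such that the following hold for every $z$, with $t=t(z)$.
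\begin{itemize}
\item[(A)] $\|Z(z,u)\|_2\le Ke^{(\sigma-\kappa)t}$ and $\|Z(z,u)\|_{5/2}\le Ke^{Kt}$.
\item[(B)] If $u,u'$ are jointly Gaussian copies of the wave, and $\|u(x)-u'(x)\|_2\le\delta$ for all $x\in\TT_K(z)$, then
$\|Z(z,u)-Z(z,u')\|_2\le K\sqrt k\,e^{Kt}\delta^\kappa$.
\end{itemize}
We write $Z(z)=Z(z,u)$, and set $Z=0$ outside $B_{R+1}$. A family $(Z_R)_{R\ge1}$ of real scores with common constants $K,\kappa$ is \emph{admissible} if it also satisfies the next two conditions.
\begin{itemize}
\item[(C)] $Z_R(gz,f\circ g^{-1})=Z_R(z,f)$ for every isometry $g$ fixing $o$.
\item[(D)] Let $\gamma$ be a unit speed geodesic and $g_R$ an isometry sending $\gamma(R)$ to $o$. For every $z\in\Hn$, the variable $Z_R^\gamma(z)=Z_R(g_Rz,u\circ g_R^{-1})$ converges in probability as $R\to\infty$.
\end{itemize}
\end{definition}

In (D), $Z_R^\gamma$ is the score of the ball $B(\gamma(R),R)$. These balls increase to a horoball. Horoballs also govern the limiting variances of the Boolean model \cite{HLS}.

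\begin{theorem}\label{t:general}
Let $\lambda\ge\sigma^2$, let $(Z_R)$ be admissible, and put $X_R=\int Z_R(z)\,dz$.
\begin{itemize}
\item[(1)] The limits $\nu=\lim\E X_R/V_R$ and $v=\lim\var(\widehat X_R)/V_R$ exist and are finite.
\item[(2)] $J_1X_R=b_Ru(o)$, where $b_R=\cov(X_R,u(o))$. If $X_R$ is even in $u$, then $b_R=0$. If $\lambda>\sigma^2$, then $b_R^2\le CV_R$.
\item[(3)] If $v>0$, then $\mathbf W_1(\widetilde X_R,\mathcal N(0,1))\le CV_R^{-c}$ for all large $R$.
\end{itemize}
\end{theorem}

We begin with a covariance estimate. Its weak dependence on $k$ will be needed for the lower bound in Theorem \ref{t:count}.

\begin{proposition}\label{p:cov}
Let $Z$ be an $\R^k$-valued score at radius $R$. If $T\ge1$ and $t(z),t(z')\le T$, then
\begin{equation}\label{e:cov}
|\E\langle\widehat Z(z),\widehat Z(z')\rangle|\le
\frac{C(T+\log k)^C\,e^{2(\sigma-\kappa)T}}{\big(1+e^{R-T}|\theta(z)-\theta(z')|\big)^{3\sigma}} .
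\end{equation}
Moreover, for every integer $T\ge0$,
\begin{equation}\label{e:tail}
\Big\|\int_{t(z)\ge T}\widehat Z(z)\,dz\Big\|_2\le C(1+\log k)^Ce^{-\kappa T/2}\,V_R^{1/2}.
\end{equation}
The constants depend only on $n,\lambda,K,\kappa$.
\end{proposition}

\begin{proof}
Put $\eps=(K+2)e^{T-R}$. If $t(z)\le T$, then $|x-\theta(z)|\le\eps$ on $\TT_K(z)$. Let $\Pi=\Pi_M^{\theta(z),\eps}$, and let $Z^M(z)$ be the conditional expectation of $Z(z)$ given the restriction of $W$ to $\EE_M(\theta(z),\eps)$. Take an independent copy $W'$ of $W$, and set
\[
u'(x)=W(\Pi e_x)+W'(e_x-\Pi e_x).
\]
Then $u'$ is a copy of $u$, and $Z^M(z)=\E[Z(z,u')\mid W]$. By (B) and \eqref{e:approx},
\begin{equation}\label{e:ZM}
\|Z(z)-Z^M(z)\|_2\le C\sqrt k\,e^{KT}2^{-\kappa M}.
\end{equation}
Choose $M=\lceil C_0(T+\log k)\rceil$ with $C_0$ large, and write
\begin{equation}\label{e:tele}
Z(z)=Z^M(z)+\sum_{j\ge1}\big(Z^{M+j}(z)-Z^{M+j-1}(z)\big).
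\end{equation}
Number the terms by $j\ge0$. The $j$th term is $\EE_{M+j}(\theta(z),\eps)$-measurable, and by (A) and \eqref{e:ZM} its norm is at most $Ce^{(\sigma-\kappa)T}2^{-\kappa j}$. Expand $Z(z')$ in the same way. Applying \eqref{e:geb} and \eqref{e:angle} to each pair of terms gives \eqref{e:cov}.

The layer $\{j\le t<j+1\}$ has volume at most $Ce^{2\sigma(R-j)}$. Since $S$ has dimension $2\sigma$,
\begin{equation}\label{e:int}
\int_{a|\theta-\theta'|\ge L}(1+a|\theta-\theta'|)^{-3\sigma}\,d\varsigma(\theta')\le Ca^{-2\sigma}(1+L)^{-\sigma}\qquad(a>0,\ L\ge0).
\end{equation}
By \eqref{e:cov} with $T=j+1$, the integral of $\widehat Z$ over this layer has squared norm at most $C(1+j+\log k)^Ce^{-2\kappa j}V_R$. Summing the norms over the layers gives \eqref{e:tail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
[Proof of (1)] Work with the ball $B(\gamma(R),R)$. The point $z_t=\gamma(t-1)$ has depth $t$, and the depth $t_R(z')$ of any fixed point increases to a finite limit. By (A), the convergence in (D) holds in $L^2$. Let $a_R(t)$ be the area of the sphere of radius $R+1-t$, divided by $V_R$. It converges as $R\to\infty$, and it is at most $Ce^{-2\sigma t}$. By (C),
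\[
\E X_R/V_R=\int_0^{R+1}a_R(t)\,\E Z^\gamma_R(z_t)\,dt,
\]
and this converges by (A) and dominated convergence.

For fixed $T$, the variance of $\int_{t<T}\widehat Z_R$, divided by $V_R$, equals
\[
\int_0^Ta_R(t)\int_{t_R(z')<T}\E\big[\widehat Z_R^\gamma(z_t)\widehat Z_R^\gamma(z')\big]\,dz'\,dt .
\]
The part with $d(z_t,z')\le\rho$ converges, by bounded convergence. Two points of $B_{R+1}$ with depths at most $T$ satisfy $d(z,z')\le T+Ce^R|\theta(z)-\theta(z')|$. So, by \eqref{e:cov} and \eqref{e:int}, the remaining part is at most $C_T(\rho-T)^{-\sigma}$ for $\rho>T$, uniformly in $R$. The whole expression therefore converges. Letting $T\to\infty$ and using \eqref{e:tail} shows that $v$ exists and is finite.

\smallskip
[Proof of (2)] The variable $J_1X_R$ lies in the closed linear span of the $u(x)$ and is rotation invariant. The rotation average of $u(x)$ is $F_\lambda(d(o,x))u(o)$, so $J_1X_R$ is a multiple of $u(o)$. It vanishes if $X_R$ is even. If $\alpha>0$, apply \eqref{e:one} to the terms of \eqref{e:tele} with $T=t+1$, where $t=t(z)$. This gives
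\[
|\cov(Z_R(z),u(o))|\le C(1+t)^Ce^{(\sigma-\kappa)t}e^{\sigma(t-R)} .
\]
Integration against $e^{2\sigma(R-t)}dt$ yields $|b_R|\le Ce^{\sigma R}$.

\smallskip
[Proof of (3)] Let $T\ge1$ be an integer. Put $\eps=(K+2)e^{T-R}$, $M=\lceil C_1T\rceil$ and $\tau=e^{-C_1T}$, with $C_1$ a large constant. For $t(z)<T$, let $\Pi_z=\Pi_M^{\theta(z),\eps}$. Define $Y(z)$ by truncating $Z_R(z)$ at $\pm1/\tau$, conditioning on the restriction of $W$ to $\EE_M(\theta(z),\eps)$, and applying $P_\tau$.

By (A), the truncation error has norm at most $Ce^{CT}\tau^{1/4}$. Apply (B) with $u'=e^{-\tau}u+\sqrt{1-e^{-2\tau}}\,u''$, where $u''$ is an independent copy of $u$. By Mehler's formula, $\|Z_R(z)-P_\tau Z_R(z)\|_2\le Ce^{KT}\tau^{\kappa/2}$. The constants in these two bounds do not depend on $C_1$. Now replace the first term of \eqref{e:tele} by $Z_R^M(z)-Y(z)$. If $C_1$ is large enough, we obtain an expansion of $Z_R(z)-Y(z)$ whose $j$th term has norm at most $Ce^{-(\sigma+1)T}2^{-\kappa j}$. Fix such a $C_1$. From \eqref{e:geb}, \eqref{e:angle} and \eqref{e:int},
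\[
\Big\|\int_{t<T}(\widehat Z_R-\widehat Y)\,dz\Big\|_2^2\le CT^Ce^{-2T}V_R .
\]
Together with \eqref{e:tail}, this shows that $G=b_Ru(o)+\int_{t<T}\widehat Y(z)\,dz$ satisfies
\begin{equation}\label{e:XG}
\|X_R-\E X_R-G\|_2\le Ce^{-\kappa T/2}V_R^{1/2}.
\end{equation}

Consider the positive operator $\Lambda=\int_{t<T}\Pi_z\,dz$. Schur's test and \eqref{e:angle} give
\[
\|\Lambda\|\le\sup_z\int_{t<T}\|\Pi_z\Pi_{z'}\|\,dz'\le CM^{4\sigma}e^{2\sigma R}\eps^{3\sigma/2}\le Ce^{CT}V_R^{1/4}.
\]
By \eqref{e:smooth}, $G\in\mathbb D^{2,4}$, and for $h\in\HH$,
\[
|\langle\DD\widehat Y(z),h\rangle|\le Ce^{CT}\|\Pi_zh\|,\qquad
|\langle\DD^2\widehat Y(z)h,h\rangle|\le Ce^{CT}\|\Pi_zh\|^2 .
\]
Integrate in $z$, using Cauchy--Schwarz for the first bound. We get
\[
\|\DD G\|\le|b_R|+Ce^{CT}V_R^{5/8},\qquad\|\DD^2G\|_{\rm op}\le Ce^{CT}V_R^{1/4}.
\]
For large $T$ and $R$ we have $\var G\ge b_R^2+vV_R/2$. Thus \eqref{e:poinc} and \eqref{e:XG} give
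\[
\mathbf W_1(\widetilde X_R,\mathcal N(0,1))\le Ce^{-\kappa T/2}+Ce^{CT}V_R^{-1/8}.
\]
Take $T=\lfloor cR\rfloor$ with $c$ small.
\end{proof}

\begin{remark}
In the first arXiv version of \cite{GP}, the variance of $\int_{B_R}(u^2-1)$ is given as being of order $RV_R$. The correct upper bound is $O(V_R)$, in agreement with Theorem \ref{t:general}. Indeed, the pairs of points of $B_R$ at distance in $[r,r+1]$ have measure $O(e^{\sigma r}V_R)$, while $F_\lambda(r)^2=O((1+r)^2e^{-2\sigma r})$. We use none of the variance estimates of \cite{GP}.
\end{remark}

\subsection{First application: nodal domains and excursion components}\label{ss:count}
Fix a level $\ell\in\R$. A \emph{component} means a connected component of $\{u\ne\ell\}$. Almost surely $\ell$ is a regular value of $u$ (Lemma \ref{l:small}). The \emph{type} of a bounded component consists of the sign of $u-\ell$ on it and its smooth ambient isotopy class. For a set $\A$ of types, let $N_\A(R)$ be the number of components with type in $\A$ and closure in $B_R$. Call $\A$ \emph{attained} if, with positive probability, some bounded component has its type in $\A$.

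\begin{theorem}\label{t:count}
Let $n\ge2$, $\lambda>\sigma^2$ and $\ell\in\R$, and let $\A$ be attained. There are $\nu,v\in(0,\infty)$ such that
\[
\E N_\A(R)\sim\nu V_R,\qquad\var N_\A(R)=(v+o(1))V_R+b_R^2,
\]
where $b_R=\cov(N_\A(R),u(o))=O(V_R^{1/2})$. For all large $R$,
\[
\mathbf W_1\big(\widetilde N_\A(R),\mathcal N(0,1)\big)\le CV_R^{-c}.
\]
\end{theorem}

The set of all types of a given sign is attained. To see this, recall that for $\lambda>\sigma^2$ the function $F_\lambda$ oscillates, so that $F_\lambda(r_0)<0$ for some $r_0$. The field $u-u(o)F_\lambda(d(o,\cdot))$ is independent of $u(o)$. Hence, with positive probability, $u(o)>\ell$ and $u<\ell$ on $\partial B_{r_0}$. The same holds with both inequalities reversed. Since $N(R)$ is even in $u$, Theorem \ref{t:main} follows from Theorem \ref{t:count}.

Fix a smooth kernel $\chi_z(x)\ge0$ that depends only on $d(z,x)$, vanishes for $d(z,x)\ge1$, and satisfies $\int\chi_z(x)\,dz=1$. Then $N_\A(R)=\int Z_R(z)\,dz$, where
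\begin{equation}\label{e:score}
Z_R(z)=\sum_{D}\chi_z(p(D))
\end{equation}
and the sum runs over the components counted by $N_\A(R)$. Let $\KK_R(z)$ be the number of all components $D$ with $\bar D\subset B_R$ and $p(D)\in B(z,1)$. Clearly $Z_R(z)\le C\KK_R(z)$. The following geometric input is proved in Sections \ref{ss:wide} and \ref{ss:stab}.

\begin{proposition}\label{p:geo}
\emph{(i)} With $t=t(z)$, we have $\E\KK_R(z)\le C$, and $\|\KK_R(z)\|_q\le C_q(1+t)e^{(n-2)t}$ for every $q<\infty$.

\emph{(ii)} The map \eqref{e:score} satisfies \emph{(B)}, with constants independent of $R\ge1$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:count}]
[Admissibility] By H\"older's inequality with $q$ large,
\[
\E\KK_R(z)^2\le(\E\KK_R(z))^{\frac{q-2}{q-1}}\,\|\KK_R(z)\|_q^{\frac q{q-1}}\le Ce^{(n-3/2)t}=Ce^{2(\sigma-1/4)t}.
\]
So (A) holds for every $\kappa\le1/4$. Condition (C) is clear.

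For (D), fix $z$. By Lemma \ref{l:apex}(i), the components that contribute to $Z_R^\gamma(z)$ for some $R$ all lie in one bounded set, so there are finitely many of them. For each one, the condition $\bar D\subset B(\gamma(R),R)$ is monotone in $R$. Its apex minimizes $d(\gamma(R),\cdot)-R$ on $\conv\bar D$. These functions converge locally uniformly to a Busemann function, which has a unique minimizer on $\conv\bar D$ because horoballs are strictly convex. Hence the apex converges, and (D) holds.

Theorem \ref{t:general} now applies. Since $\A$ is attained, $\E N_\A(\rho)>0$ for some $\rho$. For large $R$, the ball $B_R$ contains at least $cV_R$ disjoint balls of radius $\rho$, so $\nu>0$. It remains to prove that $v>0$.

\smallskip
[Positivity of $v$] Fix large integers $T$ and $k$, to be chosen independently of $R$. Put $R_j=R-1+j/k$ for $0\le j\le k$, and for $1\le j\le k$ set
\[
U_j(z)=Z_{R_j}(z)-Z_{R_{j-1}}(z),\qquad \Delta_j=\int U_j(z)\,dz=N_\A(R_j)-N_\A(R_{j-1}).
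\]
The $U_j$ are nonnegative and their sum is at most $Z_R$. So the vector $U=(U_j)_{j\le k}$ satisfies $|U|\le Z_R$, and it is a score at radius $R$ with constants independent of $k$. Since $\E N_\A(R)\sim\nu V_R$, for $R$ large in terms of $k$ we have
\begin{equation}\label{e:means}
\E\Delta_j\le CV_R/k,\qquad\sum_j\E\Delta_j\ge c_0V_R,\qquad c_0=\tfrac12\nu(1-e^{-2\sigma}).
\end{equation}

Call a pair of points of $B_{R+1}$ with depths less than $T$ \emph{near} if $|\theta(z)-\theta(z')|\le e^{6T-R}$, and \emph{far} otherwise. With $J=J_0+J_1$, orthogonality of the chaoses gives
\[
\Big\|\int_{t<T}\widehat U\,dz\Big\|_2^2=I_1-I_2+I_3,
\]
where
\begin{gather*}
I_1=\iint_{\rm near}\E\langle U(z),U(z')\rangle,\qquad
I_2=\iint_{\rm near}\E\langle JU(z),JU(z')\rangle,\\
I_3=\iint_{\rm far}\E\langle\widehat U(z),\widehat U(z')\rangle .
\end{gather*}

The product $\langle U(z),U(z')\rangle$ is a sum of nonnegative terms indexed by pairs of components. Keep only the diagonal terms $\chi_z(p(D))\chi_{z'}(p(D))$. If $t(p(D))<T-1$ and $T$ is large, all pairs of points in $B(p(D),1)$ are near, so such a term integrates to $1$. The expected number of components counted by $N_\A(R)$ with $t(p(D))\ge T-1$ is at most $\int_{t\ge T-2}\E Z_R\le Ce^{-2\sigma T}V_R$. Therefore
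\[
I_1\ge(c_0-Ce^{-2\sigma T})V_R .
\]

The $L^2$ and $L^4$ norms are equivalent on the range of $J$. By duality and interpolation,
\[
\|JU_j(z)\|_2\le C\|U_j(z)\|_{4/3}\le C\|U_j(z)\|_1^{2/3}\|U_j(z)\|_4^{1/3}\le Ce^{CT}(\E U_j(z))^{2/3}.
\]
The right side is a radial function of $z$. By H\"older's inequality and \eqref{e:means}, its integral is at most $Ce^{CT}k^{-2/3}V_R$. A cap of radius $e^{6T-R}$ has $\varsigma$-measure at most $Ce^{12\sigma T}/V_R$. Summing over $j$, we get
\[
|I_2|\le Ce^{C_2T}k^{-1/3}V_R
\]
for a constant $C_2$. Finally, \eqref{e:cov} and \eqref{e:int} with $L=e^{5T}$ give
\[
|I_3|\le C(T+\log k)^Ce^{-\sigma T}V_R .
\]

Choose $k=\lceil e^{3(C_2+1)T}\rceil$. Then $\log k\le CT$. All three error terms, and the square of the right side of \eqref{e:tail}, are thus at most $CT^Ce^{-cT}V_R$. Fixing $T$ large, we obtain
\[
\sum_{j=1}^k\var\widehat\Delta_j=\Big\|\int\widehat U\,dz\Big\|_2^2\ge\tfrac12c_0V_R
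\]
for all large $R$. The left side is at most $4\sum_{j=0}^k\var\widehat N_\A(R_j)\le4(k+1)(v+o(1))V_R$. Hence $v>0$.
\end{proof}

\begin{remark}
Bj\"orklund and Byl\'ehn \cite{BB} showed by spectral methods that invariant point processes on $\Hn$ have variance at least of volume order along a sequence of radii. That result does not apply directly to $N_\A(R)$. Replacing the condition $\bar D\subset B_R$ by a condition on one marked point of $D$ changes the count at leading order.
\end{remark}

\subsection{Second application: nodal volumes}

\begin{theorem}\label{t:volume}
Let $n\ge2$ and $\lambda\ge\sigma^2$, and put $\mu=\sqrt{\lambda/(\pi n)}\;\Gamma(\frac{n+1}2)/\Gamma(\frac n2)$. Then $\E\LL(R)=\mu V_R$. There is $v\in(0,\infty)$ such that, as $R\to\infty$,
\[
\var\LL(R)\sim vV_R,\qquad\mathbf W_1\big(\widetilde\LL(R),\mathcal N(0,1)\big)\le CV_R^{-c}.
\]
\end{theorem}

\begin{proof}
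The mean is given by the Kac--Rice formula \cite[Chapter 6]{AW}. Let $Z_R(z)$ be the integral of $\chi_z$ over $\{u=0\}\cap B_R$. It is even in $u$ and satisfies (C), and (D) holds by monotone convergence.

To check (A) and (B) we use a device of Angst and Poly \cite{AP}. Put $\varrho=(u^2+|\nabla u|^2)^{1/2}$ and $\xi=\nabla u/\varrho$. On the nodal set, $\xi$ is the unit normal. The divergence theorem on $\{\pm u>0\}\cap B_R$ gives
\[
2Z_R(z)=\int_{\partial B_R}\sgn(u)\,\chi_z\langle\xi,\partial_r\rangle-\int_{B_R}\sgn(u)\dive(\chi_z\xi).
\]
Both integrands are supported in $\bar B(z,1)$ and are bounded by $C(1+|\nabla^2u|/\varrho)$. Since $1/\varrho\in L^q(\PP)$ for all $q<3$, they are bounded in $L^{5/2}(\PP)$. This proves (A).

Let $u'$ be as in (B), with $K$ large and $\delta$ small, and fix $x\in B(z,1)$. By \eqref{e:ell}, the following hold outside an event of probability $C\delta^{1/8}$: we have $|u(x)|\ge\delta^{1/8}$, the $2$-jet of $u$ at $x$ has size at most $\delta^{-1/8}$, and it differs from that of $u'$ by at most $\delta^{1/2}$. In that case the integrands for $u$ and $u'$ differ by at most $C\delta^{1/8}$. On the exceptional event we use H\"older's inequality and the $L^{5/2}$ bound. Minkowski's inequality then gives (B).

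It remains to show that $v>0$. For $\phi\in\HH$, put $h(x)=\langle\phi,e_x\rangle$. Apply the weighted Kac--Rice formula, and regress $W(\phi)$ on $(u(x),\nabla u(x))$. A standard Gaussian vector $g\in\R^n$ satisfies $\E|g|^3=(n+1)\E|g|$, and we obtain
\[
\E\big[\LL(R)\,(W(\phi)^2-\|\phi\|^2)\big]=\mu\int_{B_R}\big(\lambda^{-1}|\nabla h|^2-h^2\big).
\]
This identifies the second chaos. By Green's formula,
\begin{equation}\label{e:J2}
J_2\LL(R)=\frac\mu2\int_{B_R}\big(\lambda^{-1}|\nabla u|^2-u^2\big)=\frac\mu{2\lambda}\int_{\partial B_R}u\,\partial_ru .
\end{equation}
Let $x,y\in\partial B_R$ be at distance $\rho$. By Wick's formula and hyperbolic trigonometry, the covariance of $u\,\partial_ru$ at $x$ and $y$ is
\[
\E[u(x)u(y)]\,\E[\partial_ru(x)\partial_ru(y)]+F_\lambda'(\rho)^2\,\frac{\tanh^2(\rho/2)}{\tanh^2R}.
\]
The first term is a product of positive semidefinite kernels, so its double integral is nonnegative. The second term is nonnegative. It is at least $c\rho^4$ for small $\rho$, since $F_\lambda'(\rho)\sim-\lambda\rho/n$. Hence $\var J_2\LL(R)\ge cV_R$.
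\end{proof}

\begin{remark}
In the plane, the analogue of \eqref{e:J2} makes the second chaos negligible; this is Berry's cancellation \cite{NPRo}. In $\Hn$ the boundary term is of leading order. Note also that admissible families form a vector space. By the Cram\'er--Wold device, $\LL(R)$, $N(R)$ and the numbers of nodal domains in finitely many isotopy classes, centered and divided by $V_R^{1/2}$, converge jointly to a Gaussian vector.
\end{remark}

\section{Boundary Expansions and Moments of Component Counts}\label{s:tech}

\subsection{Approximating plane waves}\label{ss:multipole}

\begin{proof}[Proof of Proposition \ref{p:loc}]
For $\eps>1/5$, take $\EE_M=\HH$; the three bounds are then trivial. Let $\eps\le1/5$, and let $\Gamma=\{\vartheta\in S:|\vartheta-\theta|\le5\eps\}$. The inversion
\[
w(\vartheta)=\frac{\theta-\vartheta}{|\theta-\vartheta|^2}
\]
maps $S\setminus\Gamma$ onto a ball $\Omega$ of the hyperplane $\{w\cdot\theta=\frac12\}$. This ball has center $\theta/2$ and radius comparable to $1/\eps$. The inversion carries $|\theta-\vartheta|^{-4\sigma}d\varsigma$ to a constant multiple of Lebesgue measure.

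Let $\EE_M(\theta,\eps)$ consist of the $\phi\in\HH$ that, outside $\Gamma$, have the form
\[
\phi(\vartheta)=|\theta-\vartheta|^{-2s}P(w(\vartheta)),
\]
with $P$ a complex polynomial of degree at most $2M$. There is no restriction on $\Gamma$.

Let $\zeta=x-\theta$ satisfy $|\zeta|\le\eps$. Outside $\Gamma$,
\[
e_x(\vartheta)=(1-|x|^2)^s\,|\theta-\vartheta|^{-2s}\big(1+2\zeta\cdot w+|\zeta|^2|w|^2\big)^{-s},
\]
and $\big|2\zeta\cdot w+|\zeta|^2|w|^2\big|\le11/25$. Truncating the binomial series at order $M$ changes the last factor by at most $C2^{-M}$. The product of the first two factors has norm at most $C\eps^\sigma\eps^{-\sigma}$ in $L^2(S\setminus\Gamma)$. This proves \eqref{e:approx}.

Now let $\phi\in\EE_M(\theta,\eps)$ have norm $1$. Markov's inequality for polynomials on a ball gives $\sup_\Omega|\nabla P|\le CM^2\eps\sup_\Omega|P|$. So $|P|\ge\frac12\sup_\Omega|P|$ on a subset of $\Omega$ of measure at least $c(M^2\eps)^{-2\sigma}$. It follows that
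\begin{equation}\label{e:nik}
\sup_\Omega|P|\le CM^{2\sigma}\eps^\sigma,\qquad
|\phi(\vartheta)|\le CM^{2\sigma}\eps^\sigma|\theta-\vartheta|^{-2\sigma}\quad(\vartheta\notin\Gamma).
\end{equation}

Let $\phi'\in\EE_{M'}(\theta',\eps)$ have norm $1$, and put $a=|\theta-\theta'|/\eps$. In proving \eqref{e:angle} we may assume that $a\ge20$. On each of the two caps, apply Cauchy--Schwarz, and use \eqref{e:nik} for the function belonging to the other cap. The integral of $|\phi\phi'|$ over the caps is then at most $C(MM')^{2\sigma}a^{-2\sigma}$. Outside both caps, \eqref{e:nik} bounds the integral by
\[
C(MM')^{2\sigma}\eps^{2\sigma}\int\frac{d\varsigma(\vartheta)}{|\theta-\vartheta|^{2\sigma}|\theta'-\vartheta|^{2\sigma}}\le C(MM')^{2\sigma}a^{-2\sigma}\log a .
\]
This proves \eqref{e:angle}.

For \eqref{e:one} we must bound $\int\phi\,d\varsigma$. The cap contributes at most $C\eps^\sigma$. Outside the cap, write
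\[
P(w)=P(\theta/2)+O\big(M^{2\sigma+2}\eps^{\sigma+1}|\theta-\vartheta|^{-1}\big).
\]
The error term contributes at most $CM^{2\sigma+2}\eps^\sigma$. The constant term contributes $P(\theta/2)$ times
\[
\int_{S\setminus\Gamma}|\theta-\vartheta|^{-2s}d\varsigma=c\int_{5\eps}^2r^{2i\alpha-1}(1-r^2/4)^{\sigma-1}\,dr ,
\]
and this integral is bounded uniformly in $\eps$ when $\alpha>0$.
\end{proof}

\subsection{Local estimates}
From now on $f=u-\ell$. Let $\nabla^\top f$ be the part of $\nabla f$ orthogonal to the radial direction, with the value $0$ at $o$. For $R\ge1$ define
\[
\beta_0=|f|+|\nabla f|,\qquad\beta_R=|f|+|\nabla^\top f|+|d(o,\cdot)-R| .
\]
The two lemmas of this subsection follow methods of Nazarov and Sodin \cite{NS16}.

\begin{lemma}\label{l:small}
For every $x\in\Hn$, $R\ge1$ and $\eta>0$,
\[
\PP\Big(\inf_{B(x,1)}\min(\beta_0,\beta_R)<\eta\Big)\le C\eta^{1/2}.
\]
\end{lemma}

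\begin{proof}
Assume that $\eta\le1/4$, and put $A=\eta^{-1/(2n)}$. By \eqref{e:ell}, we have $\|f\|_{C^2(B(x,2))}\le A$ outside an event of probability $CA^{-n}=C\eta^{1/2}$. Let $\beta$ be either of the two functions. If this bound holds and $\beta(y)<\eta$ for some $y\in B(x,1)$, then $\beta\le C\eta$ on $B(y,\eta/A)$. For $\beta_R$ we use here that this ball stays at distance at least $1/2$ from $o$.

Since $(f,\nabla f)$ has a bounded density, the expected volume of $\{\beta\le C\eta\}\cap B(x,2)$ is at most $C\eta^{n+1}$. By Markov's inequality, such a point $y$ exists on the event $\{\|f\|_{C^2(B(x,2))}\le A\}$ with probability at most $C\eta^{n+1}(A/\eta)^n=C\eta^{1/2}$.
\end{proof}

\begin{lemma}\label{l:local}
The number $Q(x)$ of components meeting $B(x,1)$ has finite moments of all orders.
\end{lemma}

\begin{proof}
Fix an integer $j\ge1$. Put $A=1+\|f\|_{C^j(B(x,3))}$ and $\beta=\min(1,\inf_{B(x,2)}\beta_0)$. Starting from a point of $B(x,1)$ where $f\neq0$, follow the gradient of $|f|$ at unit speed. As long as $|f|<\beta/2$, it increases at rate at least $\beta/2$. So every component meeting $B(x,1)$ contains a point of $B(x,2)$ where $|f|\ge\beta/2$.

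In normal coordinates, cover $B(x,2)$ by $C_j(A/\beta)^{n/j}$ cubes, on each of which a Taylor polynomial $P$ of degree less than $j$ satisfies $|f-P|<\beta/4$. In such a cube, the set $\{|P|>\beta/4\}$ avoids $\{f=0\}$ and contains $\{|f|\ge\beta/2\}$. It is semialgebraic of bounded complexity, so it has at most $C_j$ connected components, by the Milnor--Thom bound \cite{Mi}. Hence $Q(x)\le C_j(A/\beta)^{n/j}$. Now $A$ has all moments, $\E\beta^{-1/4}<\infty$ by Lemma \ref{l:small}, and $j$ is arbitrary.
\end{proof}

\subsection{Components seen under a wide angle}\label{ss:wide}
Say that a bounded connected set $D$ is \emph{wide at $z$} if $d(z,D)<6$, or if two points of $D$ subtend an angle of at least $1/2$ at $z$. Then
\begin{equation}\label{e:wide}
\conv\bar D\cap B(z,1)\ne\emptyset\quad\Longrightarrow\quad D\text{ is wide at }z .
\end{equation}
Indeed, use the Klein model centered at $z$. If $D$ is not wide at $z$, it lies in a half-space $\{x\cdot\omega\ge\tanh(6)\cos(1/2)\}$ with $|\omega|=1$. This half-space misses $B(z,1)=\{|x|<\tanh1\}$.

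Let $D^+$ be the open $1$-neighborhood of $D$. The next lemma is related to the theorem of Benjamini and Eldan \cite{BE} that $m(\conv D^+)\le Cm(D^+)$. We have to count the thin parts of the hull as well, and this is where connectedness is used.

\begin{lemma}\label{l:wide}
For every bounded connected $D$, we have $m\{z:D\text{ is wide at }z\}\le Cm(D^+)$.
\end{lemma}

\begin{proof}
Let $A$ be a maximal $1$-separated subset of $D$, so that $\#A\le Cm(D^+)$. The set $\{z:d(z,D)<6\}$ has volume at most $C\#A$. Let $z$ be any other point at which $D$ is wide. By connectedness, $D$ contains three points whose pairwise angles at $z$ are at least $1/4$. Replacing them by nearest points of $A$, we get three points of $A$ whose pairwise angles exceed $1/5$ and whose distances from $z$ are at least $6$.

Pass to the upper half-space model, and let $y$ be the height of $z$. Two of the three points, say $a$ and $a'$, are seen from $z$ at an angle of at least $1/10$ from the upward vertical. In the Euclidean metric of the model,
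\[
|a-z|\le Cy,\qquad|a'-z|\le Cy,\qquad|a-a'|\ge c_1y
\]
for a constant $c_1>0$. To check this, normalize $z=(0,1)$ by a similarity. The points of the closed half-space that lie outside $B(z,1)$, and are seen at an angle of at least $1/10$ from the upward vertical, form a compact set. The direction from $z$ is uniformly continuous on that set.

Enumerate $A$ as $a_1,a_2,\dots$, choosing each $a_i$ at the largest possible Euclidean distance $\delta_i$ from its predecessors, with $\delta_1=\infty$. This order does not depend on $z$. The $\delta_i$ are nonincreasing, and for every $\delta>0$ each point of $A$ is at distance less than $\delta$ from $\{a_i:\delta_i\ge\delta\}$. Apply this to $a$ and $a'$ with $\delta=c_1y/2$. We obtain two distinct points $a_j,a_i$, with $j<i$, such that
\[
c_1y/2\le\delta_i\le|a_i-a_j|\le Cy,\qquad|z-a_i|\le Cy .
\]
For each $i$, the points $z$ satisfying these inequalities have height comparable to $\delta_i$ and lie within Euclidean distance $C\delta_i$ of $a_i$. They form a set of hyperbolic volume at most $C$. Summing over $i$ completes the proof.
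\end{proof}

\begin{proof}[Proof of Proposition \ref{p:geo}(i)]
Let $\KK(z)$ be the number of bounded components that are wide at $z$. By \eqref{e:wide}, $\KK_R(z)\le\KK(z)$. We use the mass transport principle, as in \cite{BeS}. The function
\[
\Psi(x,z)=\E\sum_{D\text{ bounded}}\frac{\mathbf 1\{x\in D^+\}\,\mathbf 1\{D\text{ is wide at }z\}}{m(D^+)}
\]
is isometry invariant, so it depends only on $d(x,z)$. By Lemmas \ref{l:wide} and \ref{l:local},
\begin{equation}\label{e:mtp}
\E\KK(o)=\int\Psi(x,o)\,dx=\int\Psi(o,z)\,dz\le C\,\E Q(o)<\infty .
\end{equation}

Next, choose $C$ hyperplanes through $z$ that cut the sphere of directions at $z$ into cells of diameter less than $1/2$. A component that is wide at $z$ meets $B(z,6)$ or one of these hyperplanes. A component counted by $\KK_R(z)$ also lies in $B(z,t+3)$, by Lemma \ref{l:apex}(i). A ball of radius $t+3$ in a hyperplane is covered by $C(1+t)e^{(n-2)t}$ unit balls. So $\KK_R(z)$ is bounded by a sum of $C(1+t)e^{(n-2)t}$ variables $Q(x)$. Lemma \ref{l:local} gives the bound in $L^q$.
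\end{proof}

\begin{remark}\label{r:unbounded}
Estimate \eqref{e:mtp} shows that $u$ almost surely has an unbounded nodal domain, even for $n=2$; compare \cite{BeS}. Otherwise, start from the nodal domain containing $o$, pass to the domain just beyond its outer boundary, and repeat. This produces infinitely many bounded domains $D$ with $o\in\conv\bar D$, so that $\KK(o)=\infty$.
\end{remark}

\subsection{Stability of the count}\label{ss:stab}

\begin{proof}[Proof of Proposition \ref{p:geo}(ii)]
Let $\TT=\TT_{K_0}(z)$ be the tent of Lemma \ref{l:apex}. Choose $K$ so that $\TT_K(z)$ contains the $5$-neighborhood of $\TT$. Let $u,u',\delta$ be as in (B), and put $f'=u'-\ell$. By part (i), we may assume that $\delta$ is less than a small constant.

Let $\mathcal G$ be the event that the following hold on the $2$-neighborhood of $\TT$:
\[
|f-f'|+|\nabla f-\nabla f'|\le\delta^{1/2},\qquad\min(\beta_0,\beta_R)\ge\delta^{1/8}\ \text{ for both $f$ and $f'$}.
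\]
Cover that neighborhood by $Ce^{2\sigma t}$ unit balls. By \eqref{e:ell} and Lemma \ref{l:small},
\[
\PP(\mathcal G^c)\le Ce^{2\sigma t}\delta^{1/16}.
\]

On $\mathcal G$, put $f_\tau=f+\tau(f'-f)$ for $\tau\in[0,1]$. Let $\psi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on the $1$-neighborhood of $\TT$ and supported in its $2$-neighborhood. Let $\Phi_\tau$ be the flow of the time-dependent vector field
\[
-\psi\,(f'-f)\,\frac{\nabla f_\tau}{f_\tau^2+|\nabla f_\tau|^2}.
\]
The diffeomorphisms $\Phi_\tau$ move points by at most $\eta=C\delta^{3/8}$, and $\eta<\delta^{1/8}<1/2$. Along a trajectory that starts within distance $1/2$ of $\TT$,
\[
\frac{d}{d\tau}f_\tau(\Phi_\tau x)=\frac{(f'-f)\,f_\tau^2}{f_\tau^2+|\nabla f_\tau|^2}(\Phi_\tau x).
\]
This is a linear equation for $f_\tau(\Phi_\tau x)$ with a bounded coefficient. Hence $\Phi=\Phi_1$ satisfies $\sgn f'(\Phi x)=\sgn f(x)$ for all such $x$, including the zeros of $f$.

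Let $D$ be a component that contributes to $Z_R(z,u)$. Then $\bar D\subset\TT$, so $\Phi(D)$ is a component for $u'$, of the same type. At a point $x\in\bar D$ farthest from $o$, we have $f(x)=0$ and $\nabla^\top f(x)=0$. Thus
\[
R-d(o,x)=\beta_R(x)\ge\delta^{1/8}>\eta,
\]
and $\Phi(\bar D)\subset B_R$. The same argument applies to $\Phi^{-1}$ and the components that contribute to $Z_R(z,u')$.

So every component contributing to either score belongs to a pair $(D,\Phi(D))$, both members of which have type in $\A$ and closure in $B_R$. By Lemma \ref{l:apex}(ii), the two apexes are at distance at most $C\sqrt\eta$. Since $\chi_z$ is Lipschitz, on $\mathcal G$ we have
\[
|Z_R(z,u)-Z_R(z,u')|\le C\delta^{3/16}\big(\KK_R(z)+\KK_R'(z)\big),
\]
where $\KK_R'$ is the count for $u'$. On $\mathcal G^c$, use Cauchy--Schwarz and part (i) with $q=4$. Altogether,
\[
\|Z_R(z,u)-Z_R(z,u')\|_2\le Ce^{Ct}\delta^{1/64}.
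\]
After enlarging $K$, this is (B) with $\kappa=1/64$.
\end{proof}

\end{document}
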